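\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\G}{\mathbf G}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}

\title{The chromatic number of random triangle-free graphs at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pr\"omel and Taraz asked for the chromatic number of a uniformly random triangle-free graph with $n$ vertices and $m$ edges. We give its first-order asymptotics throughout the range in which it is unbounded. The formula is explicit unless $0.62<m/n^{3/2}<0.79$, where it is expressed through the minimizers of a variational problem.

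For $G(n,p)$ conditioned on triangle-freeness the answer is explicit at every density. The chromatic number rises to about $1.15\sqrt n/\log n$ at $p\approx4.341/\sqrt n$, drops there by a factor of about $3000$, and then decays until it is bounded.
\end{abstract}

\maketitle

\section{Introduction}

The chromatic number has been a test case for the theory of random graphs since its beginnings. Its first-order behavior was settled by Bollob\'as~\cite{Bol} and {\L}uczak~\cite{Luc91}: if $1/n\ll q\ll1$, then with high probability (whp)
\begin{equation}\label{eq:ER}
\chi(G(n,q))=(1+o(1))\frac{nq}{2\log(nq)}.
\end{equation}
This paper proves the counterpart of \eqref{eq:ER} for a uniform sample $\G$ from $\T(n,m)$, the set of triangle-free graphs on $[n]$ with $m$ edges.

In this model the chromatic number is not monotone in $m$. Almost all triangle-free graphs are bipartite~\cite{EKR}, and Osthus, Pr\"omel, and Taraz found the density at which this sets in.

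\begin{theorem}[\cite{OPT}]\label{thm:OPT}
Fix $\eps>0$. Whp, $\G$ is bipartite if $m\ge\frac{\sqrt3+\eps}4n^{3/2}\sqrt{\log n}$, and is not bipartite if $n/2\le m\le\frac{\sqrt3-\eps}4n^{3/2}\sqrt{\log n}$.
\end{theorem}

Pr\"omel and Taraz~\cite{PT} asked what $\chi(\G)$ is in the non-bipartite range. Progress has come from its two ends. For very sparse graphs one can divide tail bounds for $G(n,m)$ by the probability of triangle-freeness. At the dense end, Jenssen, Perkins, and Potukuchi~\cite{JPP} described the law of $\G$ for $m\ge\frac{13}{14}\cdot\frac14n^{3/2}\sqrt{\log n}$. They showed that as $m$ decreases, $\chi(\G)$ is first $3$, then $4$, and then unbounded. Mizgerd, Perkins, and Wang~\cite{MPW} found the scaling windows for $3$- and $4$-colorability; the second lies at $m=\frac14n^{3/2}\sqrt{\log n+\log\log n+O(1)}$.

In between, much is now known about counting and large-scale structure. {\L}uczak~\cite{Luc00} proved that for $m\gg n^{3/2}$, whp some cut of $\G$ contains all but $o(m)$ edges. For $m=\Theta(n^{3/2})$, Kwan and Pham~\cite{KP} recently expressed $\log|\T(n,m)|$ through a variational problem; see also Jenssen, Perkins, Potukuchi, and Simkin~\cite{JPPS1,JPPS2}. To our knowledge, the asymptotics of $\chi(\G)$ at these densities have remained open.

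Our main result runs from $m\gg n$ up to the $4$-colorability window of~\cite{MPW}. Throughout, we write
\[
d=\frac{2m}n,\qquad b=\frac d{\sqrt n}.
\]

\begin{theorem}\label{thm:m}
Let $\G$ be drawn uniformly from $\T(n,m)$.
\begin{itemize}
\item If $n\ll m\le0.62\,n^{3/2}$, then whp $\chi(\G)=(1+o(1))\dfrac d{2\log d}$.
\item Suppose $m\ge0.79\,n^{3/2}$. Let $\theta$ be the largest solution of $\theta=\tanh(b^2\theta^2)$, and let $D=(1-\theta)d$. If $D\to\infty$, then whp
\[
\chi(\G)=(1+o(1))\frac D{2\log D}.
\]
If $D=O(1)$, then whp $\chi(\G)=O(1)$.
\end{itemize}
\end{theorem}

For example, if $m=\frac\gamma4n^{3/2}\sqrt{\log n}$ with $\gamma\in(0,1)$ fixed, then $\chi(\G)\sim\frac\gamma{1-\gamma^2}\,n^{(1-\gamma^2)/2}(\log n)^{-1/2}$.

The next theorem covers all $m=\Theta(n^{3/2})$, including the interval omitted above. A \emph{kernel} is a symmetric integrable function $W:[0,1]^2\to[0,\infty)$. Let $t(W)=\int W(x,y)W(y,z)W(z,x)$ and
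\[
\mathcal E(W)=\frac12\int W\log W+\frac16\,t(W).
\]
Let $\mathcal M_b$ be the set of bounded kernels that minimize $\mathcal E$ among all kernels with $\int W=b$. Define
\begin{equation}\label{eq:phi}
\mad_W(P)=\sup_{X\subset P}\frac1{|X|}\int_{X\times X}W,\qquad
\varphi(W)=\inf\sum_i\mad_W(P_i),
\end{equation}
where the infimum is over finite measurable partitions $(P_i)$ of $[0,1]$. Functionals of this type were introduced for random graphs with independent edges by Martinsson, Panagiotou, Su, and Truji\'c~\cite{MPST} and by Isaev and Kang~\cite{IK}.

\begin{theorem}\label{thm:crit}
Suppose $2m/n^{3/2}\to b\in(0,\infty)$, and let $\G$ be drawn uniformly from $\T(n,m)$. Whp there is $W\in\mathcal M_b$ such that the adjacency matrix of $\G$, multiplied by $\sqrt n$, is at cut distance $o(1)$ from $W$, and
\[
\chi(\G)=(\varphi(W)+o(1))\frac{\sqrt n}{\log n}.
\]
In particular, $\chi(\G)=\Theta(\sqrt n/\log n)$ whp.
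\end{theorem}

For $1.24<b<1.58$ we do not identify $\mathcal M_b$, nor prove that the minimizer is unique. This is the only reason for the gap in Theorem~\ref{thm:m}. The binomial model jumps over these densities, so for it there is no gap.

\begin{theorem}\label{thm:p}
Let $\G$ be $G(n,p)$ conditioned on triangle-freeness, and let $c=p\sqrt n$.
\begin{itemize}
\item If $np\to\infty$ and $c\to0$, let $D=np$.
\item If $c$ tends to a positive constant, let $D=a\sqrt n$, where $(a,a')$ maximizes
\begin{equation}\label{eq:fc}
\frac14\Big(a\log\frac{ec}a+a'\log\frac{ec}{a'}\Big)-\frac{a^3+3aa'^2}{24}\qquad(0\le a\le a')
\end{equation}
at the limiting value of $c$. If there are several maximizers, the choice may depend on $\G$.
\item If $c\to\infty$, let $D=np\,e^{-np^2/2}$.
\end{itemize}
If $D\to\infty$, then whp $\chi(\G)=(1+o(1))D/(2\log D)$. If $D=O(1)$, then whp $\chi(\G)=O(1)$.
\end{theorem}

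The function \eqref{eq:fc} is analyzed in~\cite{KP}. Its maximizer satisfies $a=a'=ce^{-a^2}$ for $c<c_*\approx4.341$, and $a<a'$ for $c>c_*$. Numerically, $a$ falls from $1.15$ to $0.00036$ at $c_*$.

\subsection{The critical density}

Theorem~\ref{thm:crit} cannot be read off from large-scale structure. When $m=\Theta(n^{3/2})$, triangle-freeness has probability $e^{-\Theta(n^{3/2})}$, and this probability is known only up to a factor $e^{o(n^{3/2})}$. Halving the chromatic number of a random graph costs just $e^{-O(n\log n)}$. Color classes have size $\Theta(\sqrt n\log n)$, and the cut norm does not see sets so small.

We therefore resample small parts of $\G$. Call a pair of vertices \emph{open} if they have no common neighbor. A set with many open pairs is unlikely to be independent, because edges can be moved into it. For the lower bound, we fix an independent set $I$ and condition on $\G-I$. The neighborhoods of the vertices of $I$ become independent samples from a hard-core model; this is the local conditioning of~\cite{JPPS1}, applied to many vertices at once. Hence we need only the \emph{mean} number of open pairs in $I$, which depends on two samples at a time. We compute it from cut-norm information about $\G-I$. No cluster expansion is involved, and so $b$ can be arbitrary.

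For the upper bound, we condition on all edges not inside a set $S$ of size $\eps n$. The graph $\G[S]$ is then dominated by a binomial random subgraph of a dense host graph. We know little about this host, but a second moment argument colors random subgraphs of an arbitrary dense graph with the required number of colors.

We use two recent results. The counting formula of Kwan and Pham~\cite{KP} enters Theorem~\ref{thm:crit}. Huang and Li's solution of the triangle lower-tail problem~\cite{HL}, which builds on a computer-assisted result of~\cite{KP}, is used only to make the constant in Theorem~\ref{thm:crit} explicit.

\subsection{Outline of paper}

Section~\ref{sec:prelim} shows that $\G$ is contained in a binomial random graph of comparable density. Section~\ref{sec:sparse} gives the switching argument and treats $b\to0$. Sections~\ref{sec:structure}--\ref{sec:upper} prove Theorem~\ref{thm:crit}, and Section~\ref{sec:ordered} treats $b\to\infty$. Theorems~\ref{thm:m} and~\ref{thm:p} are deduced in Section~\ref{sec:final}.

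\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Until Section~\ref{sec:final}, $\G$ is uniform in $\T(n,m)$ and $n\ll m\le n^{3/2}\log n$. Passing to subsequences, we assume that $b$ tends to $0$, to $\infty$, or to a positive constant that we also call $b$. The same principle makes our estimates uniform in $m$. We omit immaterial floors and ceilings.

For a graph $G$ with adjacency matrix $A_G$, let $e_G(X,Y)=\one_X^{\mathsf T}A_G\one_Y$ and $\mad(G)=\max_X2e_G(X)/|X|$. Let $G_q$ be the random subgraph that keeps each edge independently with probability $q$. For a matrix $M$, let $\|M\|$ be its operator norm and $\|M\|_\square=\max_{X,Y}|\one_X^{\mathsf T}M\one_Y|$. Note that the edges of a triangle-free graph are open pairs.

Call $G$ \emph{$q$-tame} if it is a subgraph of a graph $G^+$ on $[n]$ with $\Delta(G^+)\le2nq$ and $\|A_{G^+}-q\one\one^{\mathsf T}\|\le C_0\sqrt{nq}$. Here $C_0$ is an absolute constant such that $G(n,q)$ has these two properties whp when $nq\ge\log^2n$ \cite[Theorem 5.2]{LR}. For all $X,Y$ we then have
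\begin{equation}\label{eq:mix}
\big|e_{G^+}(X,Y)-q|X||Y|\big|\le C_0\sqrt{nq|X||Y|}.
\end{equation}

\subsection{Counting triangle-free graphs}

Let $T(n,m)=|\T(n,m)|$. Put $\Phi_b(U)=\int U\log U+\frac{b^2}3t(U)$, and let $\Psi(b)$ be the minimum of $\Phi_b$ over kernels with $\int U=1$. Then
\begin{equation}\label{eq:count}
T(n,m)=e^{o(m)}\cdot
\begin{cases}
\binom{\binom n2}m&\text{if }b\to0,\\[2pt]
\binom{\binom n2}me^{-\Psi(b)m}&\text{if $b$ is constant},\\[2pt]
\binom{\lfloor n^2/4\rfloor}m&\text{if }b\to\infty.
\end{cases}
\end{equation}
For the first case, take $d^3\ll r\ll m$. Whp $G(n,m+r)$ has at most $r$ triangles, and so contains a member of $\T(n,m)$; thus $T(n,m)\ge\frac12\binom{\binom n2}m/\binom{m+r}r$. The second case is \cite[Corollary 1.2]{KP}. The third follows from {\L}uczak's theorem~\cite{Luc00} by choosing a cut, the $o(m)$ edges inside its parts, and the edges across.

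Since $\mathcal E(bU)=\frac b2(\log b+\Phi_b(U))$, the second case can be written as
\begin{equation}\label{eq:count2}
\log T(n,m)=m\big(1+\tfrac12\log n\big)-n^{3/2}\Big(\min_{\int W=b}\mathcal E(W)+o(1)\Big).
\end{equation}

\subsection{Open pairs and domination}

Let $\lambda_0$ equal $2m/n^2$, $16m/n^2$, or $4m/n^2$ in the three cases of \eqref{eq:count}, respectively.

\begin{lemma}\label{lem:open}
Whp $\G$ has at least $(1-o(1))m/\lambda_0$ open pairs.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$, and let $\delta=\eps/100$ and $j=\delta m$. By \eqref{eq:count},
\[
T(n,m-j)\le\lambda_0^{\,j}e^{o(m)}T(n,m).
\]
For constant $b$ this uses $\Psi((1-\delta)b)\ge(1-\delta)^2\Psi(b)$ and the bound $\Psi(b)\le\log2$ given by the bipartite kernel.

Suppose $G\in\T(n,m)$ has at most $L=(1-\eps)m/\lambda_0$ open pairs. Deleting $j$ random edges opens any other given pair with probability at most $2\delta$. So at least $\frac12\binom mj$ of the resulting graphs have at most $L+2\delta n^2$ open pairs, and $G$ is recovered by adding $j$ of these pairs. As $\lambda_0n^2\le16m$, the proportion of such $G$ is at most
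\[
2\lambda_0^{\,j}e^{o(m)}\binom{L+2\delta n^2}j\Big/\binom mj\le e^{o(m)}\Big(\frac{1-\eps+32\delta}{1-\delta}\Big)^j=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dom}
Let $O$ be a graph, and let $\mathbf F$ be a uniform triangle-free subgraph of $O$ with $j\to\infty$ edges. Suppose that whp there are at least $L\ge2j$ edges $f\in O\setminus\mathbf F$ for which $\mathbf F+f$ is triangle-free. Then for some $q=(1+o(1))j/L$ there is a coupling in which $\mathbf F\subset O_q$ whp.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the event in the hypothesis. List the edges of $\mathbf F$ in random order as $e_1,\dots,e_j$, condition on $e_1,\dots,e_i$, and fix another edge $e$. A graph in $\mathcal G$ containing $e$ allows at least $L$ replacements of $e$ by a new edge, and each resulting graph arises at most $j-i$ times. Hence
\[
\P[e_{i+1}=e,\ \mathcal G\mid e_1,\dots,e_i]\le1/L.
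\]
By Doob's inequality there is $\gamma=o(1)$ such that whp $\P[\mathcal G\mid e_1,\dots,e_i]\ge1-\gamma$ for all $i$. Now work with the law conditioned on $\mathcal G$. While this bound holds, $e_{i+1}$ takes each value $e$ with some probability $\rho_i(e)\le1/L'$, where $L'=(1-\gamma)L$.

Give each edge of $O$ a Poisson clock of rate $1$. When $e$ rings, accept it as $e_{i+1}$ with probability $L'\rho_i(e)$. Acceptances occur at rate $L'$, so whp all $j$ occur by some deterministic time $q=(1+o(1))j/L$. The edges that have rung by then form a copy of $O_{1-e^{-q}}$.
\end{proof}

Taking $O=K_n$ gives the following.

\begin{corollary}\label{cor:tame}
For some $q=(1+o(1))\lambda_0$ there is a coupling in which $\G\subset G(n,q)$ whp. In particular, $\G$ is whp $\max\{q,\log^2n/n\}$-tame.
\end{corollary}

Used without a parameter, ``tame'' refers to this value.

\section{Switching and the sparse regime}\label{sec:sparse}

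Let $O$ be a graph with $k$ vertices and at least $L$ edges, and let $\lambda\le1$. Let $\mathcal D$ be a decreasing family that contains $O_{\lambda/(1+\lambda)}$ with probability at least $1/2$. Harris's inequality gives
\begin{equation}\label{eq:harris}
\sum_{\substack{F\subset O,\ F\in\mathcal D\\F\text{ triangle-free}}}\lambda^{|F|}\ge\tfrac12(1+\lambda)^Le^{-\lambda^3k^3}.
\end{equation}

\begin{lemma}\label{lem:switch}
Let $\lambda=o(1)$, $\Delta=O(1/\lambda)$, and $M\gg\lambda k^2$. Fix a set $I$ of $k$ vertices and a set $\Omega$ of pairs. Let $\mathcal B$ be the set of $G\in\T(n,m)$ with $\Delta(G)\le\Delta$ such that
\begin{enumerate}
\item $I$ is independent and contains at least $L$ open pairs;
\item $\Omega$ contains $M_G\ge M$ edges of $G$ and at most $M_G/\lambda$ open pairs.
\end{enumerate}
Then $|\mathcal B|\le2T(n,m)\exp\{-(1-o(1))\lambda L+\lambda^3k^3\}$.
\end{lemma}

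\begin{proof}
Take $G\in\mathcal B$, a triangle-free set $F$ of $j\le\lambda k^2$ open pairs inside $I$, and a set $R$ of $j$ edges of $G$ in $\Omega$. Then $G'=G+F-R\in\T(n,m)$. Let $N$ be the number of open pairs of $G-R$ in $\Omega$, and give the triple $(G,F,R)$ weight $1/\binom Nj$.

The graph $G'$ determines $F=G'[I]$ and $G-R$, and $R$ consists of open pairs of $G-R$. So each $G'$ receives total weight at most $1$. On the other hand $N\le M_G/\lambda+2j\Delta$, so the triples with a given $(G,F)$ have total weight at least
\[
\Big(\frac{M_G-j}{M_G/\lambda+2j\Delta}\Big)^j\ge((1-o(1))\lambda)^j.
\]
Sum over $F$, using \eqref{eq:harris} with $\mathcal D=\{F:|F|\le\lambda k^2\}$.
\end{proof}

\begin{lemma}\label{lem:allopen}
If $G$ is $q$-tame, $nq^2\to0$, and $k\gg nq$, then every set $I$ of $k$ vertices contains $(1-o(1))\binom k2$ open pairs.
\end{lemma}

\begin{proof}
The number of other pairs is at most $\|A_{G^+}\one_I\|_2^2\le2nq^2k^2+2C_0^2nqk=o(k^2)$.
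\end{proof}

\begin{proposition}\label{prop:sparse}
If $b\to0$, then whp $\chi(\G)=(1+o(1))d/(2\log d)$.
\end{proposition}

\begin{proof}
The upper bound follows from Corollary~\ref{cor:tame} and \eqref{eq:ER}. For the lower bound, fix $\eps>0$ and let $\lambda=m/\binom n2$ and $k=2(1+\eps)\lambda^{-1}\log d$. Apply Lemmas~\ref{lem:allopen} and~\ref{lem:switch}, with $\Omega$ the set of all pairs. The probability that $\G$ is tame and a given $k$-set is independent is at most $d^{-(1+\eps-o(1))k}$. Since $\binom nk\le d^k$, whp no $k$-set is independent.
\end{proof}

\section{Structural results at the critical density}\label{sec:structure}

In Sections~\ref{sec:structure}--\ref{sec:upper}, $b$ is constant and implicit constants may depend on it.

\subsection{Independent sets of size \texorpdfstring{$O(\sqrt n)$}{O(sqrt n)}}

The following lemma is a martingale form of the greedy exposure of Kleitman and Winston~\cite{KW}.

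\begin{lemma}\label{lem:mart}
For all $C,\delta>0$ there is $\eta>0$ such that the following holds for large $n$. Let $(\Xi,\pi)$ be a finite probability space. For $y\in[n]$, let $E_y\subset\Xi$ satisfy $\pi(E_y)\le C/\sqrt n$, and let $Q_y:\Xi\to[0,C/\sqrt n]$. Let $r\le C\sqrt n$, and let $y_1,\dots,y_r$ be independent random elements of $[n]$ such that
\begin{equation}\label{eq:hyp}
\E\Big|\int f\cdot(\one_{E_{y_i}}-Q_{y_i})\,d\pi\Big|\le\frac\eta{\sqrt n}\qquad\text{for all $i$ and all }f:\Xi\to[0,1].
\end{equation}
Put $g_i=\prod_{j\le i}(1-\one_{E_{y_j}})\exp(Q_{y_j})$. Then with probability at least $1-e^{-\sqrt n/\delta}$, we have $|\int g_i\,d\pi-1|\le\delta$ for all $i\le r$.
\end{lemma}

\begin{proof}
We have $0\le g_i\le e^{C^2}$. The function $(1-\one_{E_y})e^{Q_y}-1$ is within $O(1/n)$ of $Q_y-\one_{E_y}$ in $L^1(\pi)$. So for some $C'=C'(C)$, the variables $Y_i=\sqrt n\,|\int(g_i-g_{i-1})\,d\pi|$ satisfy $Y_i\le C'$ and $\E[Y_i\mid y_1,\dots,y_{i-1}]\le C'\eta$. By convexity, $\E\exp(s\sum Y_i)\le\exp(re^{sC'}\eta)$ for $s>0$. Take $s=2/\delta^2$, and choose $\eta$ so that $Ce^{sC'}\eta\le1/\delta$. Markov's inequality gives $\P[\sum Y_i>\delta\sqrt n]\le e^{-\sqrt n/\delta}$.
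\end{proof}

Let $H$ be a graph on at most $n$ vertices, and let $Q$ be a symmetric nonnegative matrix with entries $O(n^{-1/2})$. Say that $H$ \emph{fits} $Q$ if $\Delta(H)=O(\sqrt n)$ and $\|A_H-Q\|_\square=o(n^{3/2})$. Write $Q[N]=\sum_{\{x,y\}\subset N}Q_{xy}$. A vertex is \emph{free} for $N$ if it is neither in $N$ nor adjacent to $N$. A distribution on $V(H)$ is \emph{flat} if its point masses are $O(1/n)$.

\begin{lemma}\label{lem:indep}
Suppose $H$ fits $Q$. Let $y_1,\dots,y_r$ be independent random vertices with flat laws, where $r=O(\sqrt n)$, and let $N=\{y_1,\dots,y_r\}$. Let $\mathcal I$ be the event that $N$ is an independent set of size $r$.
\begin{enumerate}
\item We have $\E[\one_{\mathcal I}\,e^{Q[N]}]=e^{o(\sqrt n)}$.
\item If $\pi$ is flat, then with probability $1-e^{-\omega(\sqrt n)}$,
\[
\sum_{x\text{ free for }N}\pi(x)\exp\Big(\sum_iQ_{xy_i}\Big)=1+o(1).
\]
\end{enumerate}
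\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mart} with $\Xi=V(H)$, with $E_y$ the closed neighborhood of $y$, and with $Q_y(x)=Q_{xy}$. For flat $\pi$, the cut-norm bound gives \eqref{eq:hyp} with $\eta=o(1)$. This proves (2).

For (1), note that $\one_{\mathcal I}e^{Q[N]}=\prod_ig_{i-1}(y_i)=:Z$. Let $\pi_i$ be the law of $y_i$ and $\bar g_i=\int g_{i-1}\,d\pi_i$. Fix a small $\delta>0$, and let $\tau$ be the first $i$ with $|\bar g_i-1|>\delta$, or $r+1$ if there is none. Then $Z'=\prod_{i<\tau}g_{i-1}(y_i)/\bar g_i$ has mean $1$. Both $Z$ and $Z'$ are at most $e^{O(\sqrt n)}$. Lemma~\ref{lem:mart}, applied to each $\pi_i$, gives $\P[\tau\le r]=e^{-\omega(\sqrt n)}$. Finally, $Z=Z'e^{O(\delta\sqrt n)}$ when $\tau>r$.
\end{proof}

\subsection{Convergence to minimizers}

Let $\delta_\square$ be the cut distance of kernels~\cite{Lov}, and identify matrices with step kernels. Fix a large constant $C=C(b)$, and let $\mathcal M$ be the set of kernels in $\mathcal M_b$ bounded by $C$. Define
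\[
\dist(G,W)=\inf_Q\big\{n^{-3/2}\|A_G-Q\|_\square+\delta_\square(\sqrt n\,Q,W)\big\},
\]
where $Q$ ranges over symmetric matrices with entries in $[0,C/\sqrt n]$.

The kernels bounded by $C$ form a compact space under $\delta_\square$. On this space $\int W$ is continuous and $\mathcal E$ is lower semicontinuous, so $\mathcal M$ is compact. Moreover, by \cite[Lemma 5.3]{BCLSV}, if $W$ is fixed and $\dist(G,W)=o(1)$, then the vertices can be ordered so that
\begin{equation}\label{eq:label}
\|A_G-W_n/\sqrt n\|_\square=o(n^{3/2}),
\end{equation}
where $W_n$ is the matrix of averages of $W$ over the $n\times n$ grid.

The next statement is the structural companion of the formula \eqref{eq:count2} from~\cite{KP}. We prove the form that we need.

\begin{proposition}\label{prop:structure}
Whp there is $W\in\mathcal M$ with $\dist(\G,W)=o(1)$.
\end{proposition}

\begin{proof}
Let $G\in\T(n,m)$ be tame. By \eqref{eq:mix} and the sparse regularity lemma~\cite{Koh}, there is an equipartition $V_1,\dots,V_K$ with $K\le\log n$ such that
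\[
\sum_{i,j}\max_{X\subset V_i,\,Y\subset V_j}|\one_X^{\mathsf T}(A_G-Q)\one_Y|=o(n^{3/2}).
\]
Here $Q$ is obtained by averaging $A_G$ over the blocks, and its entries are at most $C/\sqrt n$. In particular $\sum_{v,j}|\one_v^{\mathsf T}(A_G-Q)\one_{V_j}|=o(n^{3/2})$. Since $\Delta(G)=O(\sqrt n)$, this gives
\[
\sum_vQ[N(v)]=\tfrac12n^{3/2}\big(t(\sqrt n\,Q)+o(1)\big).
\]
For an ordering of the vertices, let $N^-(v)$ be the set of earlier neighbors of $v$. By averaging, some ordering satisfies
\begin{equation}\label{eq:order}
\sum_vQ[N^-(v)]\ge\tfrac16n^{3/2}\big(t(\sqrt n\,Q)-o(1)\big).
\end{equation}

There are $e^{O(n\log n)}$ choices for $Q$ and the ordering. Fix them, and generate a graph with independent edge probabilities $Q_{xy}$, one vertex at a time. Each $G$ associated with these choices appears with probability
\[
\exp\Big\{\tfrac12n^{3/2}\int\sqrt n\,Q\log(\sqrt n\,Q)-m\big(1+\tfrac12\log n\big)+O(n)\Big\}.
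\]
Suppose that the graph $H$ on the vertices before $v$ fits $Q$, as it does for each such $G$. Let $u=\sum_{x<v}Q_{vx}$, and let $y_1,y_2,\dots$ have law $Q_{v\cdot}/u$ on $V(H)$. Then
\[
\E\big[e^{Q[N^-(v)]};\ N^-(v)\text{ independent},\ |N^-(v)|\le C\sqrt n\big]
\le O(1)\sum_{r\le C\sqrt n}e^{-u}\frac{u^r}{r!}\,\E\big[\one_{\mathcal I}\,e^{Q[\{y_1,\dots,y_r\}]}\big].
\]
Fix $\gamma>0$. The right side is at most $e^{o(\sqrt n)}$ if $u\ge\gamma\sqrt n$, by Lemma~\ref{lem:indep}. Otherwise it is at most $e^{O(\gamma\sqrt n)}$, since the last expectation is at most $e^{C^2r}$. As $\gamma$ is arbitrary, it is always at most $e^{o(\sqrt n)}$.

Multiplying over $v$ and using \eqref{eq:order}, we find that the number of associated graphs $G$ is at most
\[
\exp\big\{m\big(1+\tfrac12\log n\big)-n^{3/2}\big(\mathcal E(\sqrt n\,Q)-o(1)\big)\big\}.
\]
By \eqref{eq:count2}, whp the matrix $Q$ of $\G$ has $\mathcal E(\sqrt n\,Q)\le\min\mathcal E+o(1)$. Also $\int\sqrt n\,Q\to b$. Compactness and semicontinuity finish the proof.
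\end{proof}

\begin{lemma}\label{lem:EL}
Let $W\in\mathcal M_b$ and write $W_x=W(x,\cdot)$. There is $c>0$ such that
\begin{equation}\label{eq:EL}
W(x,y)=c\exp(-\langle W_x,W_y\rangle)\quad\text{almost everywhere}.
\end{equation}
For each $\zeta>0$ there are a partition $P_1,\dots,P_K$ of $[0,1]$ into sets of positive measure and a symmetric matrix $(w_{ij})$ such that $|W-w_{ij}|\le\zeta$ almost everywhere on $P_i\times P_j$.
\end{lemma}

\begin{proof}
Since $z\log z$ has derivative $-\infty$ at $0$, we have $W>0$ almost everywhere. Perturbing $W$ to $W(1+sU)$, with $U$ bounded and $\int WU=0$, gives \eqref{eq:EL}. Thus $W_x=c\exp(-T_WW_x)$, where $T_W$ is the compact integral operator with kernel $W$. So, after discarding a null set, the rows $W_x$ lie in a compact subset of $L^2$. Split that subset into finitely many pieces of small diameter and apply \eqref{eq:EL} again.
\end{proof}

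Integrating \eqref{eq:EL} gives $c\ge b$. Hence every $W\in\mathcal M$ satisfies $be^{-C^2}\le W\le C$, and $\varphi(W)$ lies between the same bounds.

\section{Lower bound at the critical density}\label{sec:lower}

\begin{proposition}\label{prop:lower}
For all $W\in\mathcal M$ and $\eps>0$ there is $\eta>0$ such that
\[
\P\big[\dist(\G,W)\le\eta\text{ and }\chi(\G)<(1-2\eps)\varphi(W)\sqrt n/\log n\big]=o(1).
\]
\end{proposition}

Fix $W$ and a small $\zeta$, and take $c$, $P_j$ and $w_{ij}$ from Lemma~\ref{lem:EL}. After relabeling, the $P_j$ are intervals. In this section the constants in $O(\cdot)$ do not depend on $\zeta$ or $K$, although $o(\cdot)$ terms may. By \eqref{eq:EL},
\begin{equation}\label{eq:ELd}
\exp\Big(-\sum_l|P_l|w_{il}w_{lj}\Big)=(1+O(\zeta))\frac{w_{ij}}c.
\end{equation}
Consider disjoint vertex sets $V_1,\dots,V_K$ with $|V_j|\sim|P_j|n$. The \emph{profile} of a set $N$ is $\ell=(|N\cap V_j|)_j$. A profile has \emph{type} $i$ if $\big|\ell_j-w_{ij}|P_j|\sqrt n\big|\le2\zeta|P_j|\sqrt n$ for all $j$.

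\begin{lemma}\label{lem:rows}
Given $\delta>0$, the following holds if $\zeta$ is small and $n$ is large. Let $H$ be a graph on $V_1\cup\dots\cup V_K$ that fits a matrix $Q$ with
\begin{equation}\label{eq:Qw}
|\sqrt n\,Q_{xy}-w_{ij}|\le\zeta\qquad(x\in V_i,\ y\in V_j).
\end{equation}
Let $N$ and $N'$ be uniform independent sets of $H$ with given profiles of types $i$ and $i'$, sampled independently. Then:
\begin{enumerate}
\item with probability at least $1-e^{-\sqrt n}$, at most $(1+\delta)|N|\sqrt n/c$ vertices have no neighbor in $N$;
\item $\P[x\in N]=O(n^{-1/2})$ for every vertex $x$;
\item $\P[N\cap N'=\emptyset]\ge(1-\delta)w_{ii'}/c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be the profile of $N$ and $r=|N|$. We obtain $N$ by sampling $\ell_j$ uniform vertices from each $V_j$ and conditioning on $\mathcal I$. Over sets with profile $\ell$, the quantity $Q[N]=O(\sqrt n)$ varies by only $O(\zeta\sqrt n)$. By Lemma~\ref{lem:indep}(1), $\P[\mathcal I]=e^{-O(\sqrt n)}$.

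Apply Lemma~\ref{lem:indep}(2) with $\pi$ uniform on $V_j$, and use \eqref{eq:ELd}. With probability at least $1-e^{-\sqrt n}$, each $V_j$ contains $(1+O(\zeta))|V_j|w_{ij}/c$ vertices free for $N$. Summing over $j$ gives (1). On the same event, a vertex $x\in N\cap V_j$ can be exchanged for any of $\Omega(|V_j|)$ free vertices of $V_j$. Each resulting set arises at most $\ell_j$ times, which gives (2).

For (3), let $u(x)=\ell_j/|V_j|$ for $x\in V_j$. Fix a set $X$ and $|s|\le1$. Tilting the uniform law on each $V_j$ by $e^{s\one_X}$ keeps it flat. So by Lemma~\ref{lem:indep}(1), the tilt changes $\P[\mathcal I]$ by a factor $e^{O(\zeta\sqrt n)}$. In other words,
\[
\E e^{s|N\cap X|}=e^{O(\zeta\sqrt n)}\prod_j\Big(\frac1{|V_j|}\sum_{x\in V_j}e^{s\one_X(x)}\Big)^{\ell_j}\le\exp\big\{s\,u(X)+O((s^2+\zeta)\sqrt n)\big\}.
\]
Taking $s=\pm\sqrt\zeta$ gives
\begin{equation}\label{eq:equi}
\E\big||N\cap X|-u(X)\big|=O(\sqrt{\zeta n})\qquad\text{for every }X.
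\end{equation}
The same holds for $N'$ and the corresponding function $u'$.

Now use Lemma~\ref{lem:mart} on the probability space of $N'$. Take $E_y=\{y\in N'\}$, take $Q_y$ to be the constant $u'(y)$, and let $y_1,\dots,y_r$ be uniform in $V(H)$. The bound on $\pi(E_y)$ is (2). To check \eqref{eq:hyp}, split the vertices $y$ by the sign of the integral and apply \eqref{eq:equi} to both parts; this gives $\eta=O(\sqrt\zeta)$. So for any fixed $\delta'>0$ and small enough $\zeta$, all but $e^{-\sqrt n/\delta'}n^r$ sequences satisfy
\begin{equation}\label{eq:avoid}
\P[y_1,\dots,y_r\notin N']\ge(1-\delta')\exp\Big(-\sum_hu'(y_h)\Big).
\end{equation}
The number of orderings of possible values of $N$ is $r!\,\P[\mathcal I]\prod_j|V_j|^{\ell_j}/\ell_j!\ge e^{-O(\sqrt n)}n^r$. If $\delta'$ is small, then whp $N$ satisfies \eqref{eq:avoid}. By \eqref{eq:ELd}, $e^{-u'(N)}=(1+O(\zeta))w_{ii'}/c$, and (3) follows.
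\end{proof}

We cannot afford a union bound over vertex partitions. Instead we choose the partition at random, in a way that is insensitive to local changes of the graph. This device is the exponential mechanism of McSherry and Talwar~\cite{MT}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Assume $\eps$ is small. Let $\delta=\eps/10$, and take $\zeta\le\eps\varphi(W)/2$ small enough for Lemma~\ref{lem:rows}. Let $\mathcal G$ be the set of tame graphs in the event of the proposition. It suffices to show that for every sequence $\eta=o(1)$ we have $|\mathcal G|\le T(n,m)/n$ for large $n$. A diagonal argument then gives the same bound for some fixed $\eta$.

\emph{Choosing a partition.} Fix integers $n_j=|P_j|n+O(1)$ with sum $n$. For a partition $\mathcal P=(V_j)$ of $[n]$ with $|V_j|=n_j$, let $\disc(G,\mathcal P)$ be the minimum of $\|A_G-Q\|_\square$ over symmetric $Q$ satisfying \eqref{eq:Qw}. Define a probability distribution on these partitions by
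\[
\nu_G(\mathcal P)\propto\exp\big\{-\sqrt{(\log n)/n}\,\disc(G,\mathcal P)\big\}.
\]
Let $G\in\mathcal G$. By \eqref{eq:label}, some partition has $\disc(G,\mathcal P)=o(n^{3/2})$. There are at most $K^n$ partitions, so those within $O(n^{3/2}\log(2K)/\sqrt{\log n})$ of the minimum have $\nu_G$-measure at least $1/2$. Call them \emph{good} for $G$.

\emph{Heavy sets.} Let $\mathcal P$ be good for $G$. Call $v\in V_i$ \emph{typical} if the profile of $N(v)$ has type $i$; all but $o(n)$ vertices are typical. Write $w_{uv}=w_{ij}$ for $u\in V_i$ and $v\in V_j$. A nonempty set $I$ of typical vertices is \emph{heavy} if
\[
\sum_{\{u,v\}\subset I}w_{uv}\ge\frac{1+\eps}2|I|\sqrt n\log n.
\]
We claim that $G$ has a heavy independent set. Suppose not. Divide each $P_j$ equally among the vertices of $V_j$. An optimal coloring of $G$, restricted to the typical vertices, then partitions all but measure $o(1)$ of $[0,1]$ into $\chi(G)$ sets $U$. No subset of a color class is heavy, so
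\[
\mad_W(U)\le(1+\eps+o(1))\frac{\log n}{\sqrt n}+\zeta|U|;
\]
here rounding a measurable subset of $U$ to a set of vertices costs only $O(K/n)$. Summing gives $\varphi(W)\le(1+\eps+o(1))\chi(G)\log n/\sqrt n+\zeta+o(1)$, which contradicts $G\in\mathcal G$. This proves the claim. A minimal heavy set has size $\Theta(\sqrt n\log n)$.

\emph{Resampling.} Fix $I$ of size $k=\Theta(\sqrt n\log n)$. Let $\mathcal B_I$ be the family of Lemma~\ref{lem:switch}, where $\Omega$ is the set of pairs with exactly one end in $I$ and
\[
\lambda=\frac c{(1+\delta)\sqrt n},\qquad L=\frac{1+\eps/2}{2c}\,k\sqrt n\log n,\qquad \Delta=2C\sqrt n,\qquad M=\frac{k\sqrt n}{\log n}.
\]
Then $|\mathcal B_I|\le T(n,m)\,n^{-(1+\eps/4)k/2}$. Note that $\mathcal B_I$ does not depend on a partition.

Suppose that $\mathcal P$ is good for $G\in\mathcal G$, and that $I$ is heavy and independent. Let $\mathcal C$ be the class of graphs obtained from $G$ by replacing each $N(v)$, $v\in I$, by an independent set of $H=G-I$ with the same profile. Then $\mathcal C\subset\T(n,m)$, and in a uniform member of $\mathcal C$ these $k$ neighborhoods are independent and uniform.

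By Lemma~\ref{lem:rows}(1), such a graph whp satisfies condition (2) of Lemma~\ref{lem:switch}. By Lemma~\ref{lem:rows}(2) and a Chernoff bound, it whp has maximum degree at most $\Delta$. By Lemma~\ref{lem:rows}(3), the mean number of open pairs in $I$ is at least $(1+\eps/4)L$. This number never exceeds $k^2=O(L)$, so it is at least $L$ with probability $\Omega(\eps)$. Hence $|\mathcal C|=O(1/\eps)\,|\mathcal C\cap\mathcal B_I|$.

Two members of $\mathcal C$ differ in $O(k\sqrt n)$ edges, so their values of $\nu_G(\mathcal P)$ differ by a factor $e^{O(k\sqrt{\log n})}=n^{o(k)}$. For fixed $I$ and $\mathcal P$, distinct classes $\mathcal C$ are disjoint. Summing over $I$, $\mathcal P$, and the classes, we obtain
\[
\frac{|\mathcal G|}2\le\sum_In^{o(|I|)}\sum_{G\in\mathcal B_I}\sum_{\mathcal P}\nu_G(\mathcal P)
\le T(n,m)\sum_{k=\Theta(\sqrt n\log n)}\binom nkn^{-(1+\eps/5)k/2}.
\]
Since $\binom nk\le n^{k/2}$ in this range, the last sum is $o(1/n)$.
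\end{proof}

\section{Upper bound at the critical density}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For all $W\in\mathcal M$ and $\eps>0$ there is $\eta>0$ such that
\[
\P\big[\dist(\G,W)\le\eta\text{ and }\chi(\G)>(\varphi(W)+\eps)\sqrt n/\log n\big]=o(1).
\]
\end{proposition}

We use two facts about maximum average degree. First, every graph $G$ has an orientation with out-degrees at most $\lceil\mad(G)/2\rceil$~\cite{Hak}. Second, suppose $2e_G(X)\le a|X|+E$ for all $X$, and let $\gamma>0$. A maximal set $Z$ with $2e_G(Z)\ge(a+\gamma)|Z|$ satisfies $|Z|\le E/\gamma$ and $\mad(G-Z)\le a+\gamma$. We call deleting $Z$ \emph{trimming}.

The next lemma combines a weak second moment bound with concentration, as in Frieze~\cite{Fri}.

\begin{lemma}\label{lem:color}
Fix $a'>a>0$. Let $O$ be a graph with at most $n$ vertices, let $q=\Theta(n^{-1/2})$, and suppose $q\mad(O)\le a\sqrt n$. Then whp all but $o(n)$ vertices of $O_q$ can be properly colored with $h=a'\sqrt n/\log n$ colors.
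\end{lemma}

\begin{proof}
Orient $O$ as above and fix $\gamma\in(a/a',1)$. Call $\sigma:V(O)\to[h]$ \emph{admissible} if every vertex has at most $\gamma\log n/(2q)$ out-neighbors of its own color. By a Chernoff bound, a uniform $\sigma$ is whp admissible. Let $O^\sigma$ be the set of monochromatic edges of $O$, and put
\[
Z=\E_\sigma\big[\one\{\sigma\text{ is admissible and properly colors }O_q\}\,(1-q)^{-|O^\sigma|}\big].
\]
Then $\E Z=1-o(1)$. For independent uniform $\sigma,\sigma'$, let $\ell_{ij}$ count the vertices with colors $(i,j)$. If $\sigma$ is admissible, these vertices span at most $\gamma\ell_{ij}\log n/(2q)$ edges of $O$. Therefore
\[
\E Z^2\le\E\prod_{i,j}g(\ell_{ij}),\qquad g(\ell)=(1-q)^{-\min\{\ell^2,\ \gamma\ell\log n/(2q)\}}.
\]
The function $g$ is increasing and multinomial counts are negatively associated~\cite{JP}, so the right side is at most $(\E g(\ell_{11}))^{h^2}$.

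We have $g(\ell)=O(1)$ for $\ell\le n^{1/4}$, $g(\ell)=e^{O(\ell)}$ for $\ell\le\sqrt n$, and $g(\ell)\le n^{(\gamma/2+o(1))\ell}$ always. Since $\P[\ell_{11}=\ell]\le(O(\log^2n)/\ell)^\ell$ and $\gamma<1$, we get $\E g(\ell_{11})=O(1)$. Thus $O_q$ is $h$-colorable with probability at least $e^{-O(h^2)}=e^{-o(n)}$.

Let $Y$ be the least number of vertices whose removal makes $O_q$ $h$-colorable. It is $1$-Lipschitz under vertex exposure, and $\P[Y=0]\ge e^{-o(n)}$. Azuma's inequality gives $\E Y=o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
It suffices to prove the bound with $O(\eps)$ in place of $\eps$. Choose a partition $P_1,\dots,P_K$ such that the numbers $a_i=\mad_W(P_i)$ sum to at most $\varphi(W)+\eps$, and relabel so that the $P_i$ are intervals. Let $\gamma=\eps/K$, let $r$ be a large integer, and let $\eta$ be small.

If $\dist(\G,W)\le\eta$, then by \eqref{eq:label} there is a partition $(V_i)$ with $2e_\G(X)\le a_i\sqrt n|X|+\gamma^2n^{3/2}$ for all $X\subset V_i$. After trimming at most $\eps n$ vertices in total, $\mad(\G[V_i])\le(a_i+\gamma)\sqrt n$.

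Split $[n]$ into $r$ equal sets at random, independently of $\G$, and let $S$ be one of them. By Lemma~\ref{lem:open} and Corollary~\ref{cor:tame}, whp $S$ contains at least $n^2/(17r^2)$ open pairs, $\G[S]$ has $j\sim m/r^2$ edges, and $\Delta(\G[S])=O(\sqrt n/r)$. When $\dist(\G,W)\le\eta$, restricting an orientation of $\G[V_i]$ to $S$ shows that whp also
\begin{equation}\label{eq:madS}
\mad(\G[V_i\cap S])\le(a_i+2\gamma)\sqrt n/r.
\end{equation}

Condition on $S$, on $j$, and on the edges not inside $S$. Let $O$ be the graph of pairs in $S$ with no common neighbor outside $S$. Then $\G[S]$ is a uniform triangle-free subgraph of $O$ with $j$ edges. Whp all but $j+|S|\Delta(\G[S])^2=O(e(O)/r)$ edges of $O$ can be added to it. So whp the conditioning is such that Lemma~\ref{lem:dom} applies, giving a coupling in which whp
\[
\G[S]\subset O_q,\qquad q=(1+O(1/r))\,j/e(O)=\Theta(n^{-1/2}).
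\]
Whp $O_q$ has only $O(j/r)$ more edges than $\G[S]$. A Chernoff bound and a union bound then give
\[
q\,e_O(X)\le e_\G(X)+O(n^{3/2}/r^3)\qquad\text{for all }X\subset S.
\]
Combine this with \eqref{eq:madS}, and trim $O(n/(\gamma r^2))$ vertices from each $O[V_i\cap S]$. We obtain disjoint sets $U_1,\dots,U_K\subset S$ with
\begin{equation}\label{eq:madO}
q\mad(O[U_i])\le(a_i+3\gamma)\sqrt n/r.
\end{equation}
Replace them by a family that satisfies \eqref{eq:madO} and has the largest possible union, chosen as a function of $O$ and $q$ alone. Lemma~\ref{lem:color} now applies. Whp all but $o(n)$ vertices of $O_q[U_i]$, and so of $\G[U_i]$, can be colored with $(a_i+4\gamma)\sqrt n/(r\log n)$ colors.

Using disjoint palettes for all $S$ and $i$, we spend at most $(\varphi(W)+5\eps)\sqrt n/\log n$ colors. The uncolored set $Z$ has size at most $\eps n+O(Kn/(\gamma r))\le2\eps n$.

Finally, $\G$ is whp $q_0$-tame with $q_0=\Theta(n^{-1/2})$. Let $Z'$ be the set of vertices of $Z$ with more than $4\eps nq_0$ neighbors in $Z$. By \eqref{eq:mix}, $|Z'|=O(\sqrt n/\eps)$ and $\mad(\G[Z'])=O(n^{1/4})$, so $Z'$ needs $O(n^{1/4})$ colors. The graph $\G[Z\setminus Z']$ is triangle-free with maximum degree $O(\eps\sqrt n)$. By Johansson's bound $\chi=O(\Delta/\log\Delta)$ for triangle-free graphs (see~\cite{Mol}), it needs $O(\eps\sqrt n/\log n)$ colors.
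\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Fix $\eps>0$. For each $W\in\mathcal M$, take $\eta(W)\le\eps$ as in Propositions~\ref{prop:lower} and~\ref{prop:upper}. Finitely many of the balls with center $W$ and radius $\eta(W)/2$ cover $\mathcal M$. By Proposition~\ref{prop:structure}, whp $\dist(\G,W)\le\eta(W)$ for one of these centers. Whp this center satisfies $\chi(\G)\log n/\sqrt n=\varphi(W)+O(\eps)$. Now let $\eps\to0$ slowly.
\end{proof}

\section{The nearly bipartite regime}\label{sec:ordered}

In this section $b\to\infty$. Put $p=4m/n^2$, so that $d=np/2$ and $np^2/2=2b^2$, and let $q=pe^{-2b^2}$.

\begin{proposition}\label{prop:ordered}
Suppose $b\to\infty$ and $b\le\sqrt{\log n}$. If $nq\to\infty$, then whp $\chi(\G)=(1+o(1))nq/(2\log(nq))$. If $nq=O(1)$, then whp $\chi(\G)=O(1)$. Moreover,
\begin{equation}\label{eq:finecount}
T(n,m)=\binom{\lfloor n^2/4\rfloor}m\exp\{O(me^{-b^2/2})\}.
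\end{equation}
\end{proposition}

We follow the plan of~\cite{JPP}. First we bound the degrees of the \emph{defect graph}, formed by the edges inside the parts of a max cut. Then we view the crossing edges as an independent set. We give a direct proof with $m$ fixed.

\subsection{Defect degrees}

Whp $\G$ is tame and has a cut $(A,B)$ with $(1-o(1))m$ edges. For any tame graph with such a cut, \eqref{eq:mix} shows that $|A|,|B|\sim n/2$ and that only $o(m)$ crossing edges of $G^+$ are missing from $G$. Hence
\begin{equation}\label{eq:cross}
e_G(X,Y)=p|X||Y|+o(m)\qquad(X\subset A,\ Y\subset B).
\end{equation}
Give a vertex set $N$ the \emph{weight} $p^{|N|}$. Let $Z_G$ be the total weight of the independent sets of $G$ of size at most $5d$. Tame graphs have maximum degree at most $5d$.

\begin{lemma}\label{lem:ratio}
We have $T(n,m+1)/T(n,m)=(1+o(1))/p$, and whp $Z_\G\ge e^{(1-o(1))d}$.
\end{lemma}

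\begin{proof}
The ratio is the mean number of open non-edges of $\G$, divided by $m+1$. By Lemma~\ref{lem:open}, it suffices to show that whp $A$ and $B$ contain $o(n^2)$ open pairs. Fix a small $\eps>0$. For $u\in A$, let $X_u$ be the set of vertices of $A$ that form an open pair with $u$. By \eqref{eq:cross}, all but $o(n)$ vertices $u\in A$ have at least $d/2$ neighbors in $B$. If also $|X_u|\ge\eps n$, then \eqref{eq:mix} gives $\Omega(\eps d^2)$ edges of $G^+$ between $N(u)\cap B$ and $X_u$, all missing from $\G$. Each missing edge is counted for at most $5d$ vertices $u$. So there are only $o(n)$ such $u$, and the same holds in $B$.

For the second claim, let $\delta=\eps/20$ and $n'=(1-\delta)n$. A tame graph $G$ with $Z_G\le e^{(1-\eps)d}$ is determined by the graph $H$ on its first $n'$ vertices, by $\delta n$ independent sets of $H$, and by the edges among the last $\delta n$ vertices. We have $Z_H\le Z_G$ and $e(H)\ge m/2$. By \eqref{eq:count}, the number of such $G$ is at most
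\[
p^{-m}\sum_{m/2\le m'\le m}T(n',m')\,p^{m'}e^{(1-\eps)d\delta n}(1+p)^{\delta^2n^2/2}\le p^{-m}e^{(1-2\eps\delta+3\delta^2+o(1))m}.
\]
This is negligible compared with $T(n,m)=p^{-m}e^{(1+o(1))m}$.
\end{proof}

\begin{lemma}\label{lem:defdeg}
For every fixed $\eps>0$, whp the defect graph of each max cut of $\G$ has maximum degree at most $\eps/p$.
\end{lemma}

\begin{proof}
Fix a vertex $v$. Suppose that each triangle-free graph $H$ on $[n]\setminus\{v\}$ with $Z_H\ge e^{(1-o(1))d}$ is assigned a family of \emph{bad} sets, each of size at most $5d$, with total weight at most $\beta$. The number of $G\in\T(n,m)$ for which $N(v)$ is bad for $G-v$ is at most
\[
\beta p^{-m}\sum_Hp^{e(H)}\le\beta p^{-m}e^{-(1-o(1))d}\sum_Hp^{e(H)}Z_H\le\beta p^{-m}e^{-(1-o(1))d}\sum_{|m'-m|\le5d}T(n,m')p^{m'},
\]
where $H$ ranges over such graphs with $m-5d\le e(H)\le m$. By Lemma~\ref{lem:ratio}, this is $\beta e^{-(1-o(1))d}T(n,m)$. Also $Z_{G-v}\ge Z_G/(1+p)$. So if $\beta\le e^{(1-\Omega(1))d}$, then whp no vertex of $\G$ has a bad neighborhood.

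The sets of size at most $d/10$ have total weight at most $(20e)^{d/10}\le e^{d/2}$. Thus whp $\G$ has minimum degree at least $d/10$. We may therefore restrict to tame graphs $H=G-v$ in which a max cut $(A,B)$, chosen as a function of $H$, satisfies \eqref{eq:cross} and gives each vertex at least $d/21$ crossing edges. Now call an independent set $N$ of $H$ bad if both $Y=N\cap A$ and $Y'=N\cap B$ have size at least $\eps/p$. Let $\delta$ be small in terms of $\eps$.

Suppose first that one of them, say $Y$, has size at most $\delta d$. At least $|Y|d/21$ crossing edges leave $Y$. By \eqref{eq:mix}, $Y$ has at least $\gamma n$ neighbors in $B$, where $\gamma=\gamma(\eps)>0$. These sets $N$ therefore have total weight at most
\[
2(2e/\delta)^{\delta d}(1+p)^{(1/2-\gamma+o(1))n}\le e^{(1-\gamma)d}.
\]

Suppose instead that $|Y|,|Y'|>\delta d$. We use a fingerprint, as in~\cite{KW}. Start with $F=B$ and $Y_0=\emptyset$. While some $y\in Y$ has at least $d/b$ neighbors in $F$, add $y$ to $Y_0$ and remove its neighbors from $F$. At the end $|Y_0|\le nb/d=o(d)$ and $Y'\subset F$. Also $Y$ lies in the set $X$ of vertices of $A$ with fewer than $d/b$ neighbors in $F$. Both $X$ and $F$ are determined by $Y_0$. Since $e_H(X,F)=o(m)$, one of them has size $o(n)$ by \eqref{eq:cross}. The choices of $Y_0$ have total weight $e^{o(d)}$, so these sets $N$ have total weight at most $e^{(1+o(1))d}\,o(1)^{\delta d/2}=o(1)$.

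Hence whp every $v$ can be added to a max cut of $\G-v$ while losing at most $\eps/p$ of its edges. A cut of $\G$ that loses more than $\eps/p$ edges at $v$ is therefore not maximum.
\end{proof}

\subsection{The law of the defect graph}

\begin{lemma}\label{lem:hc}
Consider a graph with $N$ vertices and all degrees less than $\Delta$, and let $i_M$ count its independent sets of size $M$. Suppose $\xi=M\Delta/N\le1/10$. Then $i_{M-1}/i_M=(1+O(\xi))M/N$, and a uniform independent set of size $M$ contains any given vertex with probability $(1+O(\xi))M/N$.
\end{lemma}

\begin{proof}
Every independent set of size $M-1$ has between $(1-\xi)N$ and $N$ extensions, which gives the ratio. The probability of containing $x$ is $i_{M-1}/i_M$ times the probability that a uniform independent set of size $M-1$ avoids the closed neighborhood of $x$. This gives the upper bound. The upper bound for $M-1$ and a union bound give the lower bound.
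\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ordered}]
Let $\eps_0$ be a small absolute constant and $\Delta_0=\eps_0/p$. For a partition with $|A|,|B|\ge0.49n$, let $\T_{A,B}$ be the set of graphs in $\T(n,m)$ whose defect graph $\Gamma$ has $\Delta(\Gamma)\le\Delta_0$. By Lemma~\ref{lem:defdeg}, whp $\G$ lies in one of these sets.

Take a uniform member of $\T_{A,B}$. Given $\Gamma$, its crossing edges form a uniform independent set of size $m-e(\Gamma)$ in the Cartesian product $\Gamma[A]\,\square\,\Gamma[B]$, which has maximum degree at most $2\Delta(\Gamma)$. Let $w(\Gamma)$ be the number of these independent sets. The law of $\Gamma$ is proportional to $w$.

\emph{The partition is unique.} Given $\Gamma$, for every $R\subset A\times B$,
\begin{equation}\label{eq:lowtail}
\P\big[R\text{ contains at most }p|R|/100\text{ edges}\big]\le e^{-\Omega(p|R|)}.
\end{equation}
To see this, test $|R|/4$ pairs of $R$ in turn, always choosing a pair that does not conflict with an edge already found. Until more than $p|R|/100$ edges have been found, such a pair exists, and by Lemma~\ref{lem:hc} it is an edge with conditional probability at least $p/2$. A Chernoff bound gives \eqref{eq:lowtail}.

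Any other allowed partition is obtained by moving $r\le n/2$ vertices, at most $0.26n$ from each side. This turns at least $0.23rn$ crossing pairs into internal pairs. If the new defect degrees are at most $\Delta_0$, these pairs contain at most $r\Delta_0=o(prn)$ edges. By \eqref{eq:lowtail}, the probability that this happens for some partition is at most $\sum_{r\ge1}\binom nre^{-\Omega(prn)}=o(1)$. Thus $\sum_{\{A,B\}}|\T_{A,B}|=(1+o(1))T(n,m)$, and we may work in one set $\T_{A,B}$ at a time.

\emph{Adding a defect edge.} Let $u,v\in A$, and suppose that $\Gamma+uv$ is triangle-free with maximum degree at most $\Delta\le\Delta_0$. Put $\xi=p\Delta$ and $p'=m/(|A||B|)$. Adding $uv$ lowers the number of crossing edges by one, which multiplies $w$ by $(1+O(\xi))p'$. It also forbids the $|B|$ pairs $\{uy,vy\}$ with $y\in B$. Impose these constraints one at a time. By two applications of Lemma~\ref{lem:hc}, each multiplies the count by $1-(1+O(\xi))p'^2$. Hence
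\begin{equation}\label{eq:intensity}
\frac{w(\Gamma+uv)}{w(\Gamma)}=p'\exp\big\{-(1+O(\xi))p'^2|B|\big\},
\end{equation}
and likewise with $A$ and $B$ exchanged.

For small $\eps_0$ this ratio is at most $q_1=pe^{-b^2}$. Writing $|A|=(1+x)n/2$, we deduce
\[
|\T_{A,B}|\le\binom{|A||B|}m(1+q_1)^{n^2/2}\le2\binom{\lfloor n^2/4\rfloor}m\exp\{-x^2m+2me^{-b^2}\}.
\]
Since $n\le me^{-b^2/2}$, summing over partitions proves \eqref{eq:finecount}. It also lets us assume $|x|\le e^{-b^2/5}$.

The same bound on the ratio shows that $\Gamma$ is stochastically dominated by $G(n,q_1)$. So whp $\Delta(\Gamma)\le\Delta_1:=2nq_1+\log^2n$, and $p\Delta_1\le e^{-b^2/3}$. From now on, condition on $\Delta(\Gamma)\le2\Delta_1$. Then the ratio \eqref{eq:intensity} is uniformly $(1+o(1))q$.

\emph{Upper bound.} The graph $\Gamma$ is now dominated by binomial random graphs on $A$ and $B$ with edge probability $(1+o(1))q$. Color the two sides with disjoint palettes. If $nq\to\infty$, then \eqref{eq:ER} gives $(1+o(1))nq/(2\log(nq))$ colors in total. If $nq=O(1)$, a bounded number of colors suffices whp.

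\emph{Lower bound.} Let $nq\to\infty$, fix $\eps>0$, and put $k=2(1+\eps)q^{-1}\log(nq)$. By domination and Lemma~\ref{lem:allopen}, whp $\Delta(\Gamma)\le\Delta_1$ and every $k$-set contains $(1-o(1))\binom k2$ pairs that are open in $\Gamma$.

Fix a $k$-set $I$ inside one part and condition on the edges of $\Gamma$ not inside $I$. Suppose that they have these two properties. Then $\Gamma[I]$ may be any triangle-free graph of open pairs with maximum degree at most $\Delta_1$. By \eqref{eq:intensity} and \eqref{eq:harris}, $I$ is independent with conditional probability at most $(nq)^{-(1+\eps-o(1))k}$. Since $\binom nk\le(nq)^k$, whp neither part contains an independent $k$-set.

Finally, $pk\ge e^{2b^2}\log(nq)\gg\log n$, because either $b^2\ge\log\log n$ or $nq\ge n^{1/3}$. By \eqref{eq:lowtail} and a union bound, whp any $\eps k$ vertices of $A$ and any $\eps k$ vertices of $B$ are joined by an edge. So every independent set has size at most $(1+\eps)k$, and the lower bound follows.
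\end{proof}

\section{Results for \texorpdfstring{$\T(n,m)$ and $G(n,p)$}{T(n,m) and G(n,p)}}\label{sec:final}

Let $B_{a,a'}$ be the kernel equal to $a$ inside two blocks of measure $1/2$ and to $a'$ between them. If $a\le a'$, then
\begin{equation}\label{eq:phiB}
\varphi(B_{a,a'})=a.
\end{equation}
Indeed, $\mad(P)\ge a|P|$ for every $P$, with equality for each block.

Let $F(U)=\int(U\log U-U+1)$. We use the following result of Huang and Li.

\begin{theorem}[{\cite[Theorem 1.3 and Section 1.2]{HL}}]\label{thm:HL}
For $r\in(0,1)$, consider the minimizers of $F(U)$ subject to $t(U)\le r^3$, up to relabeling. There is $r_*=0.2096\ldots$ with the following properties.
\begin{itemize}
\item If $r>r_*$, the only minimizer is the constant $r$.
\item If $r<r_*$, there is a unique minimizer $B_{a_r,a_r'}$, and $0<a_r<a_r'<1$.
\item If $r=r_*$, the minimizers are the constant $r_*$ and $B_{a_*,a_*'}$, where
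\[
(a_*,a_*')=\lim_{r\uparrow r_*}(a_r,a_r')=(0.01703\ldots,\ 0.8493\ldots).
\]
\end{itemize}
\end{theorem}

It is stated in~\cite{HL} for $U\le1$. It holds for all kernels, because replacing $U$ by $\min\{U,1\}$ does not increase $t$, and decreases $F$ unless $U\le1$ already. In Appendix~\ref{app} we deduce the following.

\begin{lemma}\label{lem:min}
If $b\le1.24$, then $\mathcal M_b$ consists of the constant $b$. If $b\ge1.58$, it consists of the relabelings of $B_{b(1-\theta),\,b(1+\theta)}$, with $\theta$ as in Theorem~\ref{thm:m}; in this range $\theta$ is continuous in $b$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:m}]
For $b\to0$, use Proposition~\ref{prop:sparse}. For constant $b$, use Theorem~\ref{thm:crit}, Lemma~\ref{lem:min} and \eqref{eq:phiB}. For $b\to\infty$ we have $1-\theta\sim2e^{-2b^2}$, so $D\sim nq$ in the notation of Section~\ref{sec:ordered}. Use Proposition~\ref{prop:ordered} if $b\le\sqrt{\log n}$, and Theorem~\ref{thm:OPT} otherwise.
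\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Let $\lambda=p/(1-p)$. The number $m$ of edges has law proportional to $T(n,m)\lambda^m$, and given $m$ the graph is uniform in $\T(n,m)$. By Harris's inequality, whp $m\le n^2p$. The subgraphs of one balanced complete bipartite graph have total weight $(1+\lambda)^{\lfloor n^2/4\rfloor}$, so whp $m=\Omega(n^2p)$.

If $c\to0$, triangle-freeness has probability at least $e^{-n^3p^3}=e^{-o(n^2p)}$. A Chernoff bound gives $m\sim n^2p/2$ whp, and Proposition~\ref{prop:sparse} applies.

Let $c$ be constant. By \eqref{eq:count2}, whp $2m/n^{3/2}$ is within $o(1)$ of some $b$ for which every $W\in\mathcal M_b$ minimizes
\[
\mathcal E(W)-\frac{1+\log c}2\int W=\frac c2\Big(F(W/c)-1+\frac{c^2}3t(W/c)\Big)
\]
over all kernels. The kernel $U=W/c$ is then positive, at most $1$, and not identically $1$. So it is a minimizer in Theorem~\ref{thm:HL} for $r=t(U)^{1/3}\in(0,1)$. Hence $W=B_{a,a'}$ with $a\le a'$, and $(a,a')$ maximizes \eqref{eq:fc}. Apply Theorem~\ref{thm:crit} and \eqref{eq:phiB}.

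Let $c\to\infty$. If $c\ge\log n$, then whp $\G$ is bipartite by Theorem~\ref{thm:OPT}. Otherwise \eqref{eq:count} gives $m\sim n^2p/4$ whp, so $b\sim c/2$. If $c\ge1.9\sqrt{\log n}$, Theorem~\ref{thm:OPT} applies again. For smaller $c$, \eqref{eq:finecount} shows that near $n^2p/4$ the law of $m$ is within a factor $\exp\{O(n^2pe^{-c^2/9})\}$ of $\operatorname{Bin}(\lfloor n^2/4\rfloor,p)$. So whp $m=(1+O(e^{-c^2/20}))n^2p/4$ and $2b^2=c^2/2+o(1)$. Proposition~\ref{prop:ordered} completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:min}}\label{app}

Let $bU\in\mathcal M_b$, so that $U$ minimizes $\Phi_b$. Put $s=t(U)^{1/3}>0$ and $\kappa=1-\log r_*\in[2.562,2.563]$. For $z\ge s$, Theorem~\ref{thm:HL} gives $F(r_*U/z)\ge F(r_*)$, which rearranges to
\begin{equation}\label{eq:HLineq}
\int U\log U\ge\log z+\kappa(1-z).
\end{equation}
In particular $\Phi_b(U)\ge g(s)$, where
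\[
g(z)=\log z+\kappa(1-z)+\tfrac13b^2z^3,\qquad zg'(z)=1-\kappa z+b^2z^3.
\]

\emph{The case $b\le1.24$.} The constant kernel has value $g(1)=b^2/3<0.52$. If $s\le1/2$, then \eqref{eq:HLineq} with $z=1/2$ gives $\Phi_b(U)>0.58$, a contradiction. The function $zg'(z)$ is convex, positive at $0$ and negative at $1$. So on $(0,1]$, $g$ first increases and then decreases. As $g(1/2)>g(1)$, this rules out $1/2<s<1$. Hence $s\ge1$, and Jensen's inequality forces $U\equiv1$.

\emph{The case $b\ge1.58$.} Now $b^2>4\kappa^3/27$, so $g$ is strictly increasing. For $r\le r_*$, let $U_r$ be the two-block minimizer of Theorem~\ref{thm:HL}, scaled to have integral $1$. The constraint in that theorem is tight, so $s_r:=t(U_r)^{1/3}=2r/(a_r+a_r')$. By uniqueness, $s_r$ is continuous on $(0,r_*]$. Comparison with $B_{0,1}$ keeps $a_r+a_r'$ away from $0$, so $s_r\to0$ as $r\to0$.

Equality holds in \eqref{eq:HLineq} for $U_{r_*}$ and $z=s_{r_*}$. Thus $g(s)\le\Phi_b(U)\le\Phi_b(U_{r_*})=g(s_{r_*})$, and so $s=s_r$ for some $r\le r_*$. The kernels $rU/s$ and $B_{a_r,a_r'}$ have the same integral and the same value of $t$. Since $\Phi_b(U)\le\Phi_b(U_r)$, it follows that $F(rU/s)\le F(B_{a_r,a_r'})$. As $s<1$, the kernel $U$ is not constant, and Theorem~\ref{thm:HL} gives $U=U_r$ up to relabeling.

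Write $U=B_{1-\theta,1+\theta}$. Then $1-\theta^3=s^3\le s_{r_*}^3$, which gives $\theta>0.9$. Equation \eqref{eq:EL} for $bU$ reads $\operatorname{artanh}\theta=b^2\theta^2$. The function $\theta^{-2}\operatorname{artanh}\theta$ is strictly increasing on $[0.9,1)$. So $\theta$ is the largest solution, and it depends continuously on $b$.\qed

\end{document}
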